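\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\cB}{\mathcal B}
\newcommand{\cP}{\mathcal P}
\newcommand{\lc}{\lesssim}
\newcommand{\gc}{\gtrsim}
\newcommand{\lcc}{\lessapprox}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\ang}[1]{\langle #1\rangle}

\begin{document}

\title[Bilinear Bochner--Riesz means]{The critical index for bilinear\\ Bochner--Riesz means}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the critical index for the $L^p\times L^q\to L^r$ boundedness of the bilinear Bochner--Riesz means in the plane, and of their maximal operator, for all $p,q\ge2$. We also find the critical index for almost everywhere convergence in every dimension $d\ge2$. For $d\ge3$, a weighted norm inequality gives the sharp $L^r$ bounds when $r\ge\frac{d+1}{d-1}$, and the remaining cases are reduced to Stein's square function conjecture.
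\end{abstract}

\maketitle

\section{Introduction}\label{intro}

For Schwartz functions $f,g$ on $\R^d$, $d\ge2$, the bilinear Bochner--Riesz means of order $\alpha\ge0$ are given by
$$
\cB^\alpha_\rho(f,g)(x)=\frac1{(2\pi)^{2d}}\iint\Big(1-\frac{|\xi|^2+|\eta|^2}{\rho^2}\Big)_+^\alpha
\widehat f(\xi)\,\widehat g(\eta)\,e^{ix\cdot(\xi+\eta)}\,d\xi\,d\eta .
$$
They tend to $fg$ as $\rho\to\infty$. The bilinear Bochner--Riesz problem asks for which $\alpha$
\begin{equation}\label{main}
\|\cB^\alpha_1(f,g)\|_r\lc\|f\|_p\|g\|_q,\qquad \frac1r=\frac1p+\frac1q .
\end{equation}
The same question is asked for $\cB^\alpha_*(f,g)=\sup_{\rho>0}|\cB_\rho^\alpha(f,g)|$. Throughout, $2\le p,q\le\infty$, the exponent $r$ is as in \eqref{main}, and
$$\beta(p)=\frac{d-1}2-\frac dp .$$
Thus $\beta(p)_+$ is the conjectured critical index in the linear problem. Note that $\beta(p)$ is negative for $p$ near $2$.

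The ball multiplier ($\alpha=0$) was considered in \cite{DG}, and a systematic study of $\alpha>0$ was begun by Bernicot, Grafakos, Song and Yan \cite{BGSY}. Jeong, Lee and Vargas \cite{JLV} bounded the operator by a product of two square functions of Stein's type. They obtained \eqref{main} for
\begin{equation}\label{old}
\alpha>\beta(p)_++\beta(q)_+
\end{equation}
whenever the conjectured square function estimates are available on $L^p$ and $L^q$. By Carbery's theorem \cite{Ca} this is always so for $d=2$. Jotsaroop and Shrivastava \cite{JS} reached the same range for $\cB^\alpha_*$, improving on \cite{GHH}, \cite{JL}. In the other direction, \cite{JLV} contains the necessary condition $\alpha\ge\max\{\beta(p)-\frac d{2q},\,\beta(q)-\frac d{2p}\}$. These are the best results known to us, and they leave a gap whenever the right hand side of \eqref{old} is positive.

It turns out that neither condition is the correct one. Define
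\begin{equation}\label{index}
\alpha(p,q)=\max\Big\{0,\ \beta(p)+\beta(q),\ \frac{\beta(p)}2,\ \frac{\beta(q)}2\Big\}.
\end{equation}

\begin{theorem}\label{plane}
Let $d=2$ and $2\le p,q\le\infty$. Then $\cB^\alpha_*$ is bounded from $L^p\times L^q$ to $L^r$ if
$$\alpha>\alpha(p,q)=\max\Big\{0,\ 1-\frac2r,\ \frac14-\frac1p,\ \frac14-\frac1q\Big\},$$
and \eqref{main} fails if $\alpha<\alpha(p,q)$.
\end{theorem}

For example, the critical index for $L^2\times L^\infty\to L^2$ is $1/4$. It was previously known to lie between $0$ and $1/2$.

\subsubsection*{\bf Higher dimensions}
Let $U_t=e^{it\Delta}$, let $P_\la$ be a smooth cutoff to frequencies of size $\approx\la$, and put
$$G_Tf(x)=\Big(\frac1T\int_{-T}^T|U_tf(x)|^2\,dt\Big)^{1/2}.$$
By Plancherel's theorem in $t$, $G_RP_1$ is essentially the part of Stein's square function generated by annuli of width $1/R$; see \cite[\S5]{LRS}. In this form, Stein's conjecture asserts that
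\begin{equation}\label{S}
\|G_RP_1f\|_s\le C_\eps R^{\beta(s)+\eps}\|f\|_s,\qquad R\ge1,\quad\eps>0,
\end{equation}
for $s\ge\frac{2d}{d-1}$. Lee, Rogers and Seeger \cite[Proposition 5.1]{LRS} proved \eqref{S} for $\frac{2(d+2)}d<s\le\infty$, and the case $s=\frac{2(d+2)}d$ follows by interpolation with $L^2$. For $d=2$ this is the full range, due to Carbery.

For $d\ge3$ let $\cP$ be the convex hull of the points
$$
(0,0),\quad(\tfrac12,0),\quad\big(\tfrac12,\tfrac{d-3}{2(d+1)}\big),\quad\big(\tfrac d{2(d+2)},\tfrac d{2(d+2)}\big)
$$
and their reflections in the diagonal. It contains every $(\frac1p,\frac1q)$ with $p,q\ge2$ and $r\ge\frac{d+1}{d-1}$. On $\cP$ one has $\alpha(p,q)=d-1-d/r$.

\begin{theorem}\label{higher}
Let $d\ge3$ and $2\le p,q\le\infty$.

(i) If $(\frac1p,\frac1q)\in\cP$, then $\cB^\alpha_*$ is bounded from $L^p\times L^q$ to $L^r$ if and only if $\alpha>d-1-d/r$. The same is true of $\cB^\alpha_1$.

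(ii) Inequality \eqref{main} fails for $\alpha<\alpha(p,q)$. If \eqref{S} holds for $s=\frac{2d}{d-1}$, then $\cB_*^\alpha$ is bounded from $L^p\times L^q$ to $L^r$ for all $\alpha>\alpha(p,q)$.
\end{theorem}

The later improvements of \eqref{S} in \cite{Le}, \cite{GOW} move the diagonal vertex of $\cP$ outwards, with no change in the proof.

\subsubsection*{\bf Almost everywhere convergence}
Carbery, Rubio de Francia and Vega \cite{CRV} showed that the linear means of an $L^p$ function, $p\ge2$, converge almost everywhere for $\alpha>\beta(p)_+$, in all dimensions. Their idea was to work with $L^2$ spaces carrying power weights. The bilinear convergence results we know of (\cite{JS}, \cite{HLZ}) require at least \eqref{old}. For this problem we have an unconditional answer.

\begin{theorem}\label{ae}
Let $d\ge2$ and $2\le p,q\le\infty$. If $\alpha>\alpha(p,q)$, then for all $f\in L^p$, $g\in L^q$,
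$$\lim_{\rho\to\infty}\cB_\rho^\alpha(f,g)(x)=f(x)g(x)\quad\text{almost everywhere.}$$
If $(\beta(p)+\beta(q))_+<\alpha<\alpha(p,q)$, there are $f\in L^p$, $g\in L^q$ whose means are unbounded, as $\rho\to\infty$, at every point of a set of positive measure. If $\alpha<\beta(p)+\beta(q)$, then $\cB_1^\alpha$ has no extension to $L^p\times L^q$ which is continuous in measure.
\end{theorem}

The means of such functions are defined by the series \eqref{series} below. Observe that convergence may hold for orders which are only half the linear critical index of $g$.

\subsubsection*{\bf A weighted norm inequality}
As in \cite{JLV}, matters reduce to a product $G_RP_\la f\cdot G_RP_1g$ with $\la\le1$. Estimating the factors in $L^p$ and $L^q$ leads to \eqref{old}. We regard the first factor instead as a weight for the second. If $\beta(p)<0$, this weight cannot concentrate on the small sets where $G_RP_1g$ is large, and one gains the factor $R^{\beta(p)}$. In the plane this can be exploited with H\"older's inequality alone.

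The gain deteriorates as $\la$ decreases, and here we use the key idea of \cite{LRS}. In a weighted $L^2$ estimate for the square function, two waves meeting at angle $\mu$ interact only with the frequencies of the weight that lie in a plate of dimensions $\mu\times\dots\times\mu\times\mu^2$. Now $(G_RP_\la f)^2$ has spectrum in a ball of radius $O(\la)$, so all interactions at larger angles disappear. We quantify this as follows.

\begin{theorem}\label{weighted}
Let $d\ge3$, $s=\frac{2(d+1)}{d-1}$, $R\ge2$ and $R^{-1/2}\le\la\le1$. If $W\ge0$ and $\widehat W$ is supported in $\{|\zeta|\le\la\}$, then
$$
\int(G_RP_1g)^2\,W\,dx\le C_\eps R^{2\beta(s)+\eps}\,\la^{\frac2{d+1}}\,\|g\|_s^2\,\|W\|_{\frac{d+1}2}.
$$
\end{theorem}

For $\la=1$ this is a consequence of the Stein--Tomas theorem; compare Christ \cite{Ch}. The factor $\la^{2/(d+1)}$ is exactly what is needed to cancel the loss at low frequencies. The terms $\beta(p)/2$ and $\beta(q)/2$ in \eqref{index} come from the extreme case $\la=R^{-1/2}$, where the weighted estimate is governed by the Nikodym maximal function.

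\subsubsection*{Remark}
We show in \S\ref{necessary} that \eqref{main} also fails at $\alpha=\alpha(p,q)$ when this number equals $0$ or $\beta(p)+\beta(q)$. We do not decide the other borderline cases, and we do not treat exponents below $2$, for which see \cite{BGSY}, \cite{LW}. For $d\ge3$ the $L^r$ bounds in Theorem \ref{higher}(ii) are conditional.

\subsubsection*{Plan of the paper}
In \S\ref{products} we reduce the $L^r$ bounds to an estimate at a single scale. Theorem \ref{weighted} is proved in \S\ref{weightproof}, and the single scale estimate in \S\ref{singleproof}. Almost everywhere convergence is the subject of \S\ref{aesect}, and \S\ref{necessary} contains the counterexamples. The passage from one scale to all radii $\rho$ is carried out in Appendix \ref{radii}.

\subsubsection*{Notation}
We write $A\lc B$ for $A\le CB$, and $A\lcc B$ if $A\le C_\eps R^\eps B$ for every $\eps>0$. We set $\ang x=1+|x|$, and $M$ is the Hardy--Littlewood maximal operator. The letter $N$ denotes an exponent which may be taken as large as we please. From \S\ref{products} to \S\ref{aesect}, and in the appendix, $K,L,R,\ell,\mu$ are powers of $2$, and so is $\la$ when it occurs in $P_\la$. Fix a smooth radial $\varphi$, equal to $1$ for $|\xi|\le1$ and to $0$ for $|\xi|\ge2$, and let $\Pi_K=\varphi(D/K)$ and $P_K=\Pi_K-\Pi_{K/2}$.

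\section{Products of square functions}\label{products}

Choose $\psi\in C_c^\infty((\frac12,2))$ with $\sum_{j\in\mathbb Z}2^{-j\alpha}\psi(2^ju)=u^\alpha$ for $u>0$. Let $B_{j,\rho}$ be the bilinear operator with multiplier $\psi\big(2^j(1-\rho^{-2}(|\xi|^2+|\eta|^2))\big)$. Only $j\ge0$ can contribute, so
\begin{equation}\label{series}
\cB^\alpha_\rho=\sum_{j\ge0}2^{-j\alpha}B_{j,\rho}.
\end{equation}
Each $B_{j,\rho}$ has a Schwartz kernel, and is therefore defined for all $f,g$ which are integrable against some power of $\ang x^{-1}$. The terms $j=0,1$ are $O(Mf\cdot Mg)$, uniformly in $\rho$. For the others put
$$
N_{R,K}(f,g)=\big(G_T\Pi_Kf+G_T\Pi_{K/2}f\big)\,G_TP_Kg,\qquad T=R/K^2 .
$$
The next lemma is a version of the factorization in \cite{JLV}.

\begin{lemma}\label{pointwise}
For every $\rho>0$,
$$
\sum_{j\ge2}2^{-j\alpha}|B_{j,\rho}(f,g)|\lc\sum_{R\ge2}R^{-\alpha}\sum_{\rho/8\le K<2\rho}\big(N_{R,K}(f,g)+N_{R,K}(g,f)\big).
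$$
\end{lemma}

\begin{proof}
Let $L/2<\rho\le L$. For $j\ge2$ the multiplier of $B_{j,\rho}$ is supported where $L^2/8\le|\xi|^2+|\eta|^2\le L^2$. So we may replace $f\otimes g$ by
$$
\Pi_Lf\otimes\Pi_Lg-\Pi_{L/16}f\otimes\Pi_{L/16}g=\sum_{L/8\le K\le L}\big(\Pi_Kf\otimes P_Kg+P_Kf\otimes\Pi_{K/2}g\big).
$$
If $h_1\otimes h_2$ is one of these terms, Fourier inversion gives
$$
B_{j,\rho}(h_1,h_2)=\frac1{2\pi}\int\widehat\psi(\tau)\,e^{i2^j\tau}\,\big(U_{2^j\tau/\rho^2}h_1\big)\big(U_{2^j\tau/\rho^2}h_2\big)\,d\tau .
$$
By the Cauchy--Schwarz inequality, the part of the integral with $\ang\tau\approx2^m$, $m\ge0$, is $O(2^{-mN}G_Th_1\cdot G_Th_2)$, where $T=2^{j+m+2}/K^2$. Put $R=2^{j+m+2}$ and sum in $j$ and $m$.
\end{proof}

The main estimate concerns a single value of $K$, which we normalize to be $1$.

\begin{proposition}\label{single}
The inequality
\begin{equation}\label{singleeq}
\|G_RP_\la f\cdot G_RP_1g\|_r\lcc R^{\alpha(p,q)}\|f\|_p\|g\|_q,\qquad R^{-1}\le\la\le1,
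\end{equation}
holds in each of the following cases:

(i) $d=2$;

(ii) $d\ge3$ and $(\frac1p,\frac1q)\in\cP$;

(iii) $d\ge3$ and \eqref{S} holds for $s=\frac{2d}{d-1}$.
\end{proposition}

\begin{proposition}\label{combine}
If \eqref{singleeq} holds for the pair $(p,q)$, then
$$\big\|\sup_KN_{R,K}(f,g)\big\|_r\lcc R^{\alpha(p,q)}\|f\|_p\|g\|_q .$$
\end{proposition}

The conditions in Proposition \ref{single} are symmetric in $p$ and $q$. Hence the two propositions and Lemma \ref{pointwise} give all the positive assertions of Theorems \ref{plane} and \ref{higher}, after summing a geometric series in $R$.

\subsection*{Linear estimates}
We collect some standard facts. Integration by parts shows that, for $|t|\le T$, the convolution kernels of $U_t\Pi_\ell$ and $U_tP_\ell$ are
\begin{equation}\label{kernel}
O\big(\ell^d\ang{\ell x}^{-N}\big)\quad\text{if }|x|\ge10T\ell,\quad\text{and for all $x$ if }T\ell^2\le1 .
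\end{equation}
By unitarity,
\begin{equation}\label{L2}
\|G_Tf\|_2=\sqrt2\,\|f\|_2 .
\end{equation}
Polar coordinates and Plancherel's theorem in $t$ give
\begin{equation}\label{plancherel}
\int_\R|U_tf(x)|^2dt=c_d\int_0^\infty\Big|\int_{S^{d-1}}\widehat f(k\omega)e^{ikx\cdot\omega}d\omega\Big|^2k^{2d-3}\,dk .
\end{equation}
Together with Minkowski's inequality, the Stein--Tomas theorem (see \cite{St}) and scaling, this yields
\begin{equation}\label{ST}
\|G_RP_\la f\|_s\lc R^{-1/2}\la^{d(\frac12-\frac1s)-1}\|f\|_2,\qquad\tfrac{2(d+1)}{d-1}\le s\le\infty .
\end{equation}
Finally, $G_RP_\la f(x)=G_{\la^2R}P_1[f(\cdot/\la)](\la x)$. So if \eqref{S} holds for some $s\ge\frac{2d}{d-1}$, then
\begin{equation}\label{Slambda}
\|G_RP_\la f\|_s\lcc R^{\beta(s)}\|f\|_s,\qquad\la\le1 .
\end{equation}
When $\la^2R\le1$ we use \eqref{kernel} here in place of \eqref{S}.

\section{Proof of the weighted inequality}\label{weightproof}

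The proof of Theorem \ref{weighted} follows the scheme of \cite[\S\S2,\,4]{LRS}. At the Stein--Tomas exponent no bilinear restriction theorem is required. Throughout this section
$$s=\tfrac{2(d+1)}{d-1},\qquad\sigma=\tfrac{d+1}2\ge2,\qquad\tfrac2s+\tfrac1\sigma=1,\qquad2\beta(s)=\tfrac{d-1}{d+1}.$$
We may assume that $R$ is large, and we write $g$ for $P_1g$.

Let $\chi\ge0$ be a Schwartz function on $\R$, with $\chi\ge1$ on $[-1,1]$ and $\widehat\chi$ supported in $[-1,1]$. Put
$$\Gamma(h,h')=\frac1R\int\chi(t/R)\,U_th\,\overline{U_th'}\,dt,\qquad\Gamma(h)=\Gamma(h,h).$$
Then $(G_Rg)^2\le\Gamma(g)$ and $|\Gamma(h,h')|^2\le\Gamma(h)\Gamma(h')$. The spectrum of $\Gamma(h,h')$ consists of differences $\xi-\xi'$ with
\begin{equation}\label{radial}
\xi\in\operatorname{supp}\widehat h,\qquad\xi'\in\operatorname{supp}\widehat{h'},\qquad\big||\xi|^2-|\xi'|^2\big|\le1/R .
\end{equation}
Let $\mu_0\approx R^{-1/2}$. By the hypothesis on $\widehat W$,
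$$W=\Pi_{\mu_0}W+\sum_{\mu_0<\mu\le2\la}P_\mu W .$$
It therefore suffices to prove
\begin{equation}\label{mupiece}
\Big|\int\Gamma(g)\,P_\mu W\Big|\lcc R^{2\beta(s)}\mu^{\frac2{d+1}}\|g\|_s^2\|W\|_\sigma,\qquad\mu_0<\mu\le2,
\end{equation}
and the same bound, with $\mu=\mu_0$, for $\Pi_{\mu_0}W$.

\subsection*{The terms $\mu>\mu_0$}
Use a smooth angular partition of unity to write $g=\sum_\theta g_\theta$. Here $\theta$ runs over a maximal $\mu/10$-separated subset of $S^{d-1}$, and $\widehat{g_\theta}$ is supported within angle $\mu/5$ of $\theta$. Interpolation between $L^2$ and $L^\infty$ gives
\begin{equation}\label{sectors}
\sum_\theta\|g_\theta\|_s^s\lc\|g\|_s^s .
\end{equation}
We claim that
\begin{equation}\label{sectorST}
\|\Gamma(g_\theta)\|_{s/2}\lcc(\mu^2R)^{2\beta(s)}\|g_\theta\|_s^2 .
\end{equation}
Write $g_\theta=S_\theta g_\theta$, where $S_\theta$ is a smooth cutoff to a slightly larger truncated sector. The times $|t|>R^{1+\eps}$ contribute $O(R^{-N})\|g_\theta\|_s^2$. For the other times, since $\mu^2R\gc1$, integration by parts shows that the kernel of $U_tS_\theta$ is $O(R^{-N}\ang x^{-N})$ outside the tube
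$$|x\cdot\theta|\le R^{1+2\eps},\qquad|x-(x\cdot\theta)\theta|\le\mu R^{1+2\eps}.$$
Hence it is enough to estimate $\Gamma(S_\theta h)$ for $h$ supported in a translate of this tube. For such $h$, \eqref{plancherel}, the Stein--Tomas theorem and H\"older's inequality give
$$\|\Gamma(S_\theta h)\|_{s/2}\lc R^{-1}\|h\|_2^2\lcc R^{-1}(\mu^{d-1}R^d)^{\frac2{d+1}}\|h\|_s^2 ,$$
which is \eqref{sectorST}.

Only pairs with $|\theta-\theta'|\lc\mu$ contribute to $\sum_{\theta,\theta'}\int\Gamma(g_\theta,g_{\theta'})P_\mu W$. For these pairs, the points in \eqref{radial} satisfy $\xi\cdot\theta=|\xi|+O(\mu^2)$ and $\xi'\cdot\theta=|\xi'|+O(\mu^2)$. As $1/R\lc\mu^2$, the spectrum of $\Gamma(g_\theta,g_{\theta'})$ lies in the slab $|\zeta\cdot\theta|\le C\mu^2$. So we may replace $P_\mu W$ by $A_\theta P_\mu W$, where $A_\theta$ has multiplier $\varphi\big((\zeta\cdot\theta)\theta/(C\mu^2)\big)$.

A point $\zeta$ with $|\zeta|\approx\mu$ lies in the support of $O(\mu^{-(d-2)})$ of these multipliers. Interpolating the resulting $L^2$ bound with the trivial $L^\infty$ bound, we get
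\begin{equation}\label{overlap}
\Big(\sum_\theta\|A_\theta P_\mu W\|_\sigma^\sigma\Big)^{1/\sigma}\lc\mu^{-(d-2)/\sigma}\|W\|_\sigma .
\end{equation}
Now apply H\"older's inequality in $x$ and in $\theta$, together with \eqref{sectors}, \eqref{sectorST} and \eqref{overlap}. The left hand side of \eqref{mupiece} is then
$$\lcc(\mu^2R)^{2\beta(s)}\mu^{-(d-2)/\sigma}\|g\|_s^2\|W\|_\sigma .$$
The power of $\mu$ is $\frac{2(d-1)}{d+1}-\frac{2(d-2)}{d+1}=\frac2{d+1}$, as required.

\subsection*{The lowest frequencies of the weight}
This time write $g=\sum_\kappa g_\kappa$, using a smooth partition of unity adapted to a grid of cubes $\kappa$ of side $\mu_0$ and centers $\xi_\kappa$. Only cubes at distance $O(\mu_0)$ from each other interact against $\Pi_{\mu_0}W$. Thus
$$\Big|\int\Gamma(g)\,\Pi_{\mu_0}W\Big|\lc\sum_\kappa\int\Gamma(g_\kappa)\,|\Pi_{\mu_0}W| .$$
The kernel of $U_t$, cut off smoothly to a dilate of $\kappa$, is
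$$O\big(\ang{t/R}^N\mu_0^d\ang{\mu_0(x-2t\xi_\kappa)}^{-N}\big).$$
By the Cauchy--Schwarz inequality, $\Gamma(g_\kappa)\lc\mathcal K_\kappa*|g_\kappa|^2$. Here $\mathcal K_\kappa$ is an even, $L^1$-normalized kernel which decays rapidly away from the tube of length $R$ and radius $R^{1/2}$ in the direction $\xi_\kappa$.

We use two classical estimates, both recorded in \cite[\S2 and Lemma 4.4]{LRS}. The first is Carleson's inequality for congruent cubes, $\|\sum_\kappa|g_\kappa|^2\|_{s/2}\lc\|g\|_s^2$. The second is C\'ordoba's bound for the Nikodym maximal function \cite{Co},
$$\big\|\sup_\kappa\mathcal K_\kappa*|w|\big\|_\sigma\lcc R^{\frac{d-2}{2\sigma}}\|w\|_\sigma,\qquad\sigma\ge2 .$$
They show that
$$\Big|\int\Gamma(g)\,\Pi_{\mu_0}W\Big|\lcc R^{\frac{d-2}{d+1}}\|g\|_s^2\|W\|_\sigma .$$
Since $R^{\frac{d-2}{d+1}}\approx R^{2\beta(s)}\mu_0^{2/(d+1)}$, Theorem \ref{weighted} follows. \qed

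\section{Proof of the single scale estimate}\label{singleproof}

\subsection*{Preliminary reductions}
The left hand side of \eqref{singleeq} is the norm of the bilinear expression $R^{-1}(U_tP_\la f)(U_{t'}P_1g)$ in $L^r(\R^d;L^2([-R,R]^2))$. Estimates for it can therefore be interpolated. Thus in proving Proposition \ref{single} we need only consider the vertices of the polygons on which $\alpha(p,q)$ is an affine function of $(\frac1p,\frac1q)$.

Next, tile $\R^d$ by cubes $Q$ of side $R^{1+\eps}$, and let $Q^*$ be the concentric cube with $30$ times the side. Since $\la\ge1/R$, \eqref{kernel} shows that the part of $f$ outside $Q^*$ contributes $O(R^{-N}Mf)$ to $G_RP_\la f$ on $Q$. The same holds for $g$. The operators $G_RP_\la$ are bounded on $L^p$ with norm $O(R^C)$, so these parts are negligible. The remaining terms can be summed over $Q$ by H\"older's inequality. We may thus assume that $f$ and $g$ are supported in one cube $Q^*$, and then
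\begin{equation}\label{local}
\|f\|_s\lcc R^{\frac ds-\frac dp}\|f\|_p\quad(s\le p),\qquad\|g\|_s\lcc R^{\frac ds-\frac dq}\|g\|_q\quad(s\le q).
\end{equation}

Lastly, the bilinear expression above has spectrum in $\{|\zeta|\le4\}$. By Bernstein's inequality and \eqref{local}, we have the following.
\begin{itemize}
\item[$(*)$] If \eqref{singleeq} holds with the exponent $\beta(p)+\beta(q)$ for one pair $(p,q)$, it holds with the exponent $\beta(\tilde p)+\beta(\tilde q)$ whenever $\tilde p\ge p$ and $\tilde q\ge q$.
\end{itemize}

In the arguments which use only \eqref{L2}, \eqref{ST} and \eqref{Slambda}, we let $(h_1,h_2)$ be either $(f,g)$ or $(g,f)$. We write $H_1,H_2$ for the corresponding factors in \eqref{singleeq}. In this way a vertex and its reflection are treated together.

\subsection*{Proof of (i)}
For $d=2$ the vertices are
$$(0,0),\qquad\text{the four points of }\{\tfrac14,\tfrac12\}^2,\qquad(\tfrac12,0),\quad(\tfrac38,0),$$
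and the reflections of the last two. For the first five it suffices to use H\"older's inequality with \eqref{L2} and \eqref{Slambda}, since $\beta(4)=0$ and $\beta(\infty)=\frac12$.

At the others $\alpha(p,q)=\frac14$. By \eqref{ST}, $\|H_1\|_\infty\lc R^{-1/2}\|h_1\|_2$, uniformly in the frequency. Interpolating this with the $L^2$ and $L^4$ bounds, we obtain
$$\|H_1\|_4\lc R^{-1/4}\|h_1\|_2,\qquad\|H_1\|_8\lcc R^{-1/4}\|h_1\|_{8/3}.$$
On the other hand $\|H_2\|_4\lcc\|h_2\|_4\lcc R^{1/2}\|h_2\|_\infty$, by \eqref{Slambda} and \eqref{local}. Hence
$$\|H_1H_2\|_p\lcc R^{1/4}\|h_1\|_p\|h_2\|_\infty,\qquad p=2,\ \tfrac83 .$$

\subsection*{Proof of (ii)}
We prove \eqref{singleeq} with the exponent $\beta(p)+\beta(q)$. At the diagonal vertex $p=q=\frac{2(d+2)}d$ this follows from \eqref{Slambda}. By $(*)$ it remains to consider the pairs $(2,q_0)$ and $(q_0,2)$, where $\frac1{q_0}=\frac{d-3}{2(d+1)}$. Let $s$ and $\sigma$ be as in \S\ref{weightproof}, so that $r=s/2$ and $s\le q_0$.

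For the pair $(q_0,2)$, we use \eqref{Slambda}, \eqref{ST} and \eqref{local} to get
\begin{align*}
\|G_RP_\la f\|_s\,\|G_RP_1g\|_s&\lcc R^{\beta(s)-\frac12}\|f\|_s\|g\|_2\\
&\lcc R^{\beta(q_0)+\beta(2)}\|f\|_{q_0}\|g\|_2 .
\end{align*}

For the pair $(2,q_0)$ the same argument loses a power of $\la$, and we use Theorem \ref{weighted} to recover it. Let $F=G_RP_\la f$ and $\la'=\max\{\la,R^{-1/2}\}$. Then
\begin{equation}\label{Fbound}
\|F\|_s\lc R^{-1/2}(\la')^{-\frac1{d+1}}\|f\|_2 .
\end{equation}
This is \eqref{ST} if $\la=\la'$. Otherwise \eqref{kernel} and Young's inequality give the better bound $\la^{d/(d+1)}\|f\|_2$.

Tile $\R^d$ by cubes $Q$ of side $1/\la'$ and centers $x_Q$, and let $m_Q=\sup_QF$. The spectrum of $F^2$ lies in $\{|\zeta|\le4\la\}$. Writing $F^2$ as its convolution with a reproducing kernel, we see that
$$\sum_Q|Q|\,m_Q^s\lc\|F\|_s^s .$$
Let $\phi\ge0$ be a Schwartz function with $\phi\ge1$ on $[-\frac12,\frac12]^d$ and with $\widehat\phi$ supported in the unit ball. Put
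$$\vartheta=\frac s{2\sigma}=\frac2{d-1}\le1,\qquad W(x)=\sum_Qm_Q^{2\vartheta}\,\phi(\la'(x-x_Q)).$$
Then $W\ge F^{2\vartheta}$, the spectrum of $W$ lies in $\{|\zeta|\le\la'\}$, and $\|W\|_\sigma\lc\|F\|_s^{2\vartheta}$. Since $\frac1r=\frac{1-\vartheta}s+\frac12$, H\"older's inequality and Theorem \ref{weighted} give
\begin{align*}
\|F\cdot G_RP_1g\|_r&\le\|F\|_s^{1-\vartheta}\Big(\int(G_RP_1g)^2\,W\Big)^{1/2}\\
&\lcc R^{\beta(s)}(\la')^{\frac1{d+1}}\|F\|_s\|g\|_s .
\end{align*}
The power of $\la'$ cancels the one in \eqref{Fbound}. By \eqref{local} the last expression is $\lcc R^{\beta(2)+\beta(q_0)}\|f\|_2\|g\|_{q_0}$.

\subsection*{Proof of (iii)}
Let $s_*=\frac{2d}{d-1}$ and $\frac1{q_1}=\frac{d-3}{2d}$, so that $\beta(s_*)=0$ and $\beta(q_1)=1$. The vertices are
$$\text{the four points of }\{\tfrac1{s_*},\tfrac12\}^2,\qquad(\tfrac12,\tfrac1{q_1}),\quad(\tfrac12,0),\quad(0,0),$$
and their reflections. At the first four, $\alpha(p,q)=0$, and we use \eqref{L2} and \eqref{Slambda}.

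For $s=\frac{2d}{d-2}$ the power of $\la$ in \eqref{ST} vanishes. Hence, with $\frac1r=\frac12+\frac1{q_1}=\frac{d-2}{2d}+\frac1{s_*}$,
\begin{align*}
\|H_1H_2\|_r\le\|H_1\|_{\frac{2d}{d-2}}\|H_2\|_{s_*}&\lcc R^{-1/2}\|h_1\|_2\|h_2\|_{s_*}\\
&\lcc R^{1/2}\|h_1\|_2\|h_2\|_{q_1}.
\end{align*}
As $\frac12=\beta(2)+\beta(q_1)$, the remaining vertices follow from $(*)$. This completes the proof of Proposition \ref{single}. \qed

\section{Almost everywhere convergence}\label{aesect}

Let $B$ be the unit ball. In the spirit of \cite{CRV}, we replace $L^p$ by a larger space of locally square integrable functions. For $a\ge-\frac12$ let
$$\|f\|_{[a]}=\sup_{\varrho\ge1}\varrho^{-a-\frac12}\|f\|_{L^2(\varrho B)} .$$
By H\"older's inequality, $\|f\|_{[\beta(p)]}\lc\|f\|_p$. If $a>\beta(p)$, every $f\in L^p$ is a limit of test functions in the norm $\|\cdot\|_{[a]}$, even when $p=\infty$.

\begin{proposition}\label{localmax}
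Let $a,b\ge-\frac12$ and $\gamma=\max\{0,a+b,\frac a2,\frac b2\}$. If $\alpha>\gamma$, then
$$\Big\|\sup_{\rho\ge16}\sum_{j\ge0}2^{-j\alpha}|B_{j,\rho}(f,g)|\Big\|_{L^1(B)}\lc\|f\|_{[a]}\|g\|_{[b]} .$$
For each fixed $\rho\ge16$, the estimate without the supremum holds for $\alpha>(a+b)_+$, with a constant depending on $\rho$.
\end{proposition}

\begin{proof}
We first show that, for $T>0$ and $\ell\ge1$,
\begin{equation}\label{locallinear}
\begin{aligned}
\|G_TP_\ell f\|_{L^2(B)}&\lc\ang{T\ell}^a\|f\|_{[a]},\\
\|G_T\Pi_1f\|_{L^2(B)}&\lc\ang T^a\|f\|_{[a]}.
\end{aligned}
\end{equation}
The local smoothing inequality (see \cite{Sj}) states that
$$\int_\R\int_B|U_tP_\ell h|^2\,dx\,dt\lc\ell^{-1}\|h\|_2^2 .$$
The same bound with $\ell=1$ holds for $\Pi_1$, by \eqref{plancherel} and the Cauchy--Schwarz inequality on the sphere, because $d\ge2$. Let $\varrho=\ang{T\ell}$. Taking \eqref{L2} into account, we have $\|G_TP_\ell h\|_{L^2(B)}\lc\varrho^{-1/2}\|h\|_2$. Apply this to the restriction of $f$ to $20\varrho B$, whose $L^2$ norm is $O(\varrho^{a+1/2}\|f\|_{[a]})$. By \eqref{kernel} the rest of $f$ contributes $O(\varrho^{-1/2}\|f\|_{[a]})$. This proves \eqref{locallinear} for $P_\ell$, and the argument for $\Pi_1$ is identical.

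Normalize so that $\|f\|_{[a]}=\|g\|_{[b]}=1$. Let $f^0,g^0$ be the restrictions of $f,g$ to $20B$. On $B$, the terms $j=0,1$ are $O\big((1+Mf^0)(1+Mg^0)\big)$. By Lemma \ref{pointwise} and symmetry it suffices to prove
\begin{equation}\label{localN}
\big\|\sup_{K\ge2}N_{R,K}(f,g)\big\|_{L^1(B)}\lcc R^\gamma .
\end{equation}

Suppose first that $K\le R$; there are $O(\log R)$ such $K$. Write $\Pi_K=\Pi_1+\sum_{1<\ell\le K}P_\ell$, and likewise for $\Pi_{K/2}$. Then \eqref{locallinear}, with $T=R/K^2$, gives
\begin{equation}\label{twoterms}
\|N_{R,K}(f,g)\|_{L^1(B)}\lcc\ang{R/K}^{a+b}+\ang{R/K^2}^a\ang{R/K}^b .
\end{equation}
The first term is $O(R^\gamma)$. The second is comparable to a power function of $K$ on each of the intervals $[1,R^{1/2}]$ and $[R^{1/2},R]$. At $K=1,R^{1/2},R$ its values are comparable to $R^{a+b}$, $R^{b/2}$ and $1$, so it too is $O(R^\gamma)$.

Now suppose that $K>R$, so that $TK\le1$. By \eqref{kernel}, the square functions of $f-f^0$ and $g-g^0$ occurring in $N_{R,K}$ are $O(K^{-1})$ on $B$. In view of \eqref{L2}, all terms containing one of them can be summed in $K$. Finally
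$$\big\|\sup_KN_{R,K}(f^0,g^0)\big\|_1\lcc1$$
by Proposition \ref{combine}, since \eqref{singleeq} is trivial for $p=q=2$. This proves \eqref{localN}.

For fixed $\rho$ only finitely many $K$ occur in Lemma \ref{pointwise}. For each of them the right hand side of \eqref{twoterms} is $O_K(R^{a+b})$, which gives the last assertion.
\end{proof}

\begin{proof}[Proof of the convergence in Theorem \ref{ae}]
Let $\alpha>\alpha(p,q)$. Choose $a>\beta(p)$ and $b>\beta(q)$ such that $\alpha>\max\{0,a+b,\frac a2,\frac b2\}$. Choose test functions with $\|f-f_n\|_{[a]}\to0$ and $\|g-g_n\|_{[b]}\to0$. The means of $(f_n,g_n)$ converge uniformly to $f_ng_n$. Hence $\limsup_{\rho\to\infty}|\cB^\alpha_\rho(f,g)-fg|$ is at most
$$\sup_{\rho\ge16}|\cB^\alpha_\rho(f-f_n,g)|+\sup_{\rho\ge16}|\cB^\alpha_\rho(f_n,g-g_n)|+|fg-f_ng_n| .$$
This tends to $0$ in $L^1(B)$ by Proposition \ref{localmax}. The same applies to every translate of $B$.
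\end{proof}

\section{Necessary conditions}\label{necessary}

The negative assertions of Theorems \ref{plane} and \ref{higher} are contained in the following statement.

\begin{proposition}\label{nec}
Let $d\ge2$ and $\alpha\ge0$. If \eqref{main} holds, then
$$\alpha>\beta(p)+\beta(q),\qquad\alpha\ge\tfrac12\max\{\beta(p),\beta(q)\},\qquad\alpha>0 .$$
\end{proposition}

We shall use that the norm of $\cB^\alpha_\rho$ does not depend on $\rho$, by scaling.

\subsection*{Two focusing waves}
Let $\chi\ge0$ be smooth and supported in $[\frac25,\frac35]$, with $\chi(\frac12)>0$. For large $L$ define $f_L^\pm$ by
$$\widehat{f^\pm_L}(\xi)=\chi(|\xi|^2)\exp\Big(iL\big(|\xi|^2\pm(|\xi|^2-\tfrac12)^2\big)\Big).$$
Write the phase as $Lh(|\xi|^2)$. On the support, $\frac45\le h'\le\frac65$. The Hessian of $h(|\xi|^2)$ has the eigenvalues $2h'$ and $2h'\pm8|\xi|^2$, none of which vanish. By stationary phase $|f_L^\pm|\lc L^{-d/2}$, and $|f^\pm_L(x)|\lc(L+|x|)^{-N}$ unless $|x|\approx L$. In particular
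\begin{equation}\label{chirpnorm}
\|f_L^+\|_p\|f_L^-\|_q\lc L^{\frac dr-d}.
\end{equation}

In the integral defining $\cB^\alpha_1(f_L^+,f_L^-)(x)$, carry out the angular integrations, and use the variables $u=1-|\xi|^2-|\eta|^2$ and $v=|\xi|^2-|\eta|^2$. The two phases add up to $L-Lu(1+v)$, so
$$\cB_1^\alpha(f^+_L,f^-_L)(x)=e^{iL}\iint u_+^\alpha\,e^{-iLu(1+v)}A(u,v,x)\,du\,dv .$$
Here $A$ is smooth, compactly supported in $(u,v)$, independent of $L$, and vanishes for $|v|>\frac15$. For $x\in B$ we have $A\ge0$ and $A(0,0,x)\gc1$, since $\int_{S^{d-1}}e^{iy\cdot\omega}d\omega>0$ for $|y|\le1$. The $u$-integral equals
$$\Gamma(\alpha+1)\big(iL(1+v)\big)^{-\alpha-1}A(0,v,x)+O(L^{-\alpha-2}),$$
where $\Gamma$ now denotes the gamma function. Therefore
\begin{equation}\label{focus}
\cB_1^\alpha(f^+_L,f^-_L)(x)=e^{iL}(iL)^{-\alpha-1}\big(c(x)+O(L^{-1})\big),\qquad c(x)\approx1\text{ on }B .
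\end{equation}
Comparing with \eqref{chirpnorm}, we see that \eqref{main} forces $\alpha\ge d-1-d/r=\beta(p)+\beta(q)$. If this inequality fails, then suitable multiples of $f_L^+$ and $f_L^-$ tend to $0$ in $L^p$ and $L^q$ while their means stay bounded below on $B$. This is the last assertion of Theorem \ref{ae}.

Suppose that $\alpha=d-1-d/r$. Then $r>1$, because $\alpha\ge0$. Let $L$ run over $J$ large powers of $2$, let $\epsilon_L$ be independent random signs, and put
$$f=\sum_L\epsilon_L\,e^{-iL}L^{\frac d2-\frac dp}f^+_L,\qquad g=\sum_L\epsilon_L\,L^{\frac d2-\frac dq}f^-_L .$$
The pointwise bounds above give $\|f\|_p\lc J^{1/p}$ and $\|g\|_q\lc J^{1/q}$. The mixed terms in $\cB_1^\alpha(f,g)$ have mean zero. So by \eqref{focus} the expectation of $\cB^\alpha_1(f,g)$ has modulus $\gc J$ on $B$. Thus \eqref{main} would imply $J\lc J^{1/r}$, which is false for large $J$.

\subsection*{A weight of low frequency}
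Let $\chi\ge0$ now be a smooth function on $\R^d$, supported in $\{|\xi|\le\frac12\}$, with $\chi(0)>0$. Define $f$ by $\widehat f=\chi$. We shall construct, for large $L$, Schwartz functions $g_L$ such that
\begin{equation}\label{lowfreq}
\begin{gathered}
\|g_L\|_q\lc L^{\frac dq-1},\\
\big|\big\{x\in B:|\cB^\alpha_L(f,g_L)(x)|\ge cL^{\frac{d-3}2-2\alpha}\big\}\big|\ge c,
\end{gathered}
\end{equation}
with $c>0$ independent of $L$. The quotient of the two powers of $L$ is $L^{\beta(q)-2\alpha}$. So \eqref{main} implies $\alpha\ge\beta(q)/2$, and by symmetry $\alpha\ge\beta(p)/2$.

Let $\phi\in C_c^\infty((1,2))$ be nonnegative and not identically zero, and set $\Psi(u)=\int\phi(t)e^{itu}dt$. Let $\{\eta_\nu\}$ be a maximal $1$-separated subset of the sphere $|\eta|=L$. It has $\approx L^{d-1}$ elements. Define
$$\widehat{g_\nu}(\eta)=\Psi(L^2-|\eta|^2)\,\chi(\eta-\eta_\nu).$$
Then $g_\nu=\int\phi(t)e^{itL^2}U_t[e^{ix\cdot\eta_\nu}f]\,dt$, and so $|g_\nu(x)|\lc\int_1^2\ang{x-2t\eta_\nu}^{-N}dt$. It follows that
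$$\sum_\nu|g_\nu(x)|\lc\int_1^2\big\langle|x|-2tL\big\rangle^{d-N}dt\lc L^{-1}\ang{x/L}^{-d-1}.$$
Hence $\|\sum_\nu\pm g_\nu\|_q\lc L^{d/q-1}$ for every choice of signs.

With the substitution $u=L^2-|\eta|^2$ we have
$$\cB^\alpha_L(f,g_\nu)(x)=\frac{L^{-2\alpha}}{(2\pi)^{2d}}\int\chi(\xi)e^{ix\cdot\xi}\int(u-|\xi|^2)_+^\alpha\,\Psi(u)\,I_\nu(u,x)\,du\,d\xi,$$
where
$$I_\nu(u,x)=\frac1{2k}\int_{|\eta|=k}\chi(\eta-\eta_\nu)e^{ix\cdot\eta}\,dS(\eta),\qquad k=\sqrt{L^2-u},$$
and $I_\nu=0$ for $|u|>2L$. For $x\in B$,
$$|I_\nu(0,x)|\approx L^{-1},\qquad|I_\nu(u,x)-I_\nu(0,x)|\lc|u|L^{-2}.$$
Moreover, by the formula for the Fourier transform of $u_+^\alpha$,
$$\int\chi(\xi)e^{ix\cdot\xi}\int(u-|\xi|^2)^\alpha_+\Psi(u)\,du\,d\xi=c_\alpha\iint\chi(\xi)\frac{\phi(t)}{t^{\alpha+1}}e^{i(x\cdot\xi+t|\xi|^2)}\,dt\,d\xi$$
with $c_\alpha\ne0$. The last phase has modulus at most $1$, so this integral is bounded away from zero on $B$. We conclude that $|\cB^\alpha_L(f,g_\nu)|\gc L^{-1-2\alpha}$ on $B$. By the Paley--Zygmund inequality and Fubini's theorem, there is a choice of signs for which $g_L=\sum_\nu\pm g_\nu$ satisfies \eqref{lowfreq}.

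\begin{proof}[Proof of the divergence in Theorem \ref{ae}]
By symmetry we may assume that $(\beta(p)+\beta(q))_+<\alpha<\beta(q)/2$. Keep the same $f$. By the last assertion of Proposition \ref{localmax}, each of the maps $g\mapsto\cB_L^\alpha(f,g)$, $L=16,17,\dots$, is bounded from $L^q$ to $L^1(B)$. Suppose that $\sup_L|\cB_L^\alpha(f,g)|$ were finite almost everywhere on $B$ for every $g\in L^q$. By Banach's principle this maximal function would then tend to $0$ in measure as $\|g\|_q\to0$. This contradicts \eqref{lowfreq}.
\end{proof}

\subsection*{The ball multiplier}
It remains to exclude $\alpha=0$. This was done in \cite{DG} when one of $p,q,r'$ is less than $2$; see also \cite{Ga}. The short argument below is a variant of Meyer's lemma in \cite{Fe}, and we do not claim it as new.

Suppose that \eqref{main} holds with $\alpha=0$. By what was just proved, $p,q<\infty$. For a unit vector $\omega$, let $H_\omega$ be the operator whose multiplier is the characteristic function of $\{\eta\cdot\omega<0\}$. As $L\to\infty$,
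$$e^{-iLx\cdot\omega}\,\cB_L^0\big(f,e^{iLx\cdot\omega}g\big)\to f\cdot H_\omega g$$
pointwise. Khintchine's inequality and Fatou's lemma give
$$\Big\|f\Big(\sum_\nu|H_{\omega_\nu}g_\nu|^2\Big)^{1/2}\Big\|_r\lc\|f\|_p\Big\|\Big(\sum_\nu|g_\nu|^2\Big)^{1/2}\Big\|_q$$
for arbitrary unit vectors $\omega_\nu$. Taking the supremum over $f$, we get the $\ell^2$-valued $L^q$ inequality for half-space multipliers, which Fefferman \cite{Fe} disproved for $q>2$. So $q=2$, and similarly $p=2$. But
$$e^{-2iLx\cdot\omega}\,\cB^0_{\sqrt2L}\big(e^{iLx\cdot\omega}f,e^{iLx\cdot\omega}g\big)\to H_\omega(fg),$$
and this limit is not integrable if $\int fg\ne0$. The proof of Proposition \ref{nec} is complete. \qed

\appendix
\section{Combining the dyadic radii}\label{radii}

We prove Proposition \ref{combine}. We may restrict $K$ to a finite set. Let $T=R/K^2$, and write
$$\Pi_K=\Pi_{K/R}+\sum_{1/R<\la\le1}P_{\la K},$$
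with the analogous formula for $\Pi_{K/2}$. There are $O(\log R)$ values of $\la$.

Fix $\la$, and let $\widetilde P_K=P_{K/2}+P_K+P_{2K}$, so that $P_K=P_K\widetilde P_K$. Since $\frac1r=\frac1p+\frac1q$, inequality \eqref{singleeq} rescales to
$$\|G_TP_{\la K}f\cdot G_TP_Kg\|_r\lcc R^{\alpha(p,q)}\|\widetilde P_{\la K}f\|_p\|\widetilde P_Kg\|_q .$$
Bound the supremum in $K$ by the $\ell^r$ norm and apply H\"older's inequality. As $(\sum_K\|\widetilde P_Kh\|_s^s)^{1/s}\lc\|h\|_s$ for $2\le s\le\infty$, these terms satisfy the asserted estimate.

We are left with
$$\mathcal L(f,g)=\sup_K\,G_T\Pi_{K/R}f\cdot G_TP_Kg .$$
We claim that
\begin{equation}\label{verylow}
\|\mathcal L(f,g)\|_r\lcc R^{(d-1)(\frac12-\frac1r)_+}\|f\|_p\|g\|_q .
\end{equation}
This suffices, since $(d-1)(\frac12-\frac1r)\le d-1-\frac dr$ for $r\ge2$. By interpolation, as in \S\ref{singleproof}, we may take $p,q\in\{2,\infty\}$.

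Since $T(K/R)^2\le1$, \eqref{kernel} gives
\begin{equation}\label{flat}
\sup_QG_T\Pi_{K/R}f\lc\inf_QMf
\end{equation}
for every dyadic cube $Q$ of side $R/K$. If $q=2$, then \eqref{verylow} follows from \eqref{flat} and the bound $\sum_K\|G_TP_Kg\|_2^2\lc\|g\|_2^2$. If $p=q=\infty$, it follows from \eqref{flat} and \eqref{S} with $s=\infty$.

Finally let $p=2$ and $q=\infty$. For a dyadic cube $Q$ of side $R/K$ put $\nu_Q=\int_Q(G_TP_Kg)^2$. Let $Q_0$ be a dyadic cube of side $\ell$, and split $g$ into its parts inside and outside the concentric cube of side $30\ell$. We use \eqref{L2} for the first part. For $K\ge R/\ell$, the second part contributes $O((K\ell)^{-1}\|g\|_\infty)$ to $G_TP_Kg$ on $Q_0$, by \eqref{kernel}. Hence
$$\sum_{Q\subset Q_0}\nu_Q=\sum_{K\ge R/\ell}\int_{Q_0}(G_TP_Kg)^2\lc|Q_0|\,\|g\|_\infty^2 .$$
By \eqref{flat} and Carleson's embedding theorem,
$$\|\mathcal L(f,g)\|_2^2\lc\sum_Q\big(\inf_QMf\big)^2\nu_Q\lc\|g\|_\infty^2\|Mf\|_2^2\lc\|f\|_2^2\|g\|_\infty^2 .$$
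This proves \eqref{verylow}, and with it Proposition \ref{combine}. \qed

\end{document}
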